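\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{obs}[thm]{Observation}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\OG}{\mathrm{OG}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\eps}{\varepsilon}
\newcommand{\be}{\mathbf e}
\newcommand{\bs}{\mathbf s}
\newcommand{\bt}{\mathbf t}
\newcommand{\bu}{\mathbf u}
\newcommand{\bx}{\mathbf x}
\newcommand{\bz}{\mathbf z}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}

\begin{document}
\title[Manin's conjecture for hyperplane sections]{Manin's conjecture for hyperplane sections of Grassmannians and spinor varieties}
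\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove Manin's conjecture, with Peyre's constant, for all smooth hyperplane sections of Grassmannians and of split spinor varieties over $\Q$ of dimension at least three. The asymptotic formula also holds for all singular hyperplane sections, apart from the Schubert divisors in Grassmannians. For Grassmannians the error term saves a power of the height.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

For a non-zero integer vector $\xi$ put $h(\xi)=|\xi|/\gcd(\xi)$, where $|\cdot|$ is the Euclidean norm. This defines a height on projective space, and for a quasi-projective variety $X/\Q$ we set
$$N_X(B)=\#\{x\in X(\Q):h(x)\le B\}.$$
When $X$ is a Fano variety, Manin's conjecture \cite{FMT}, as refined by Peyre \cite{Peyre}, predicts an asymptotic formula for $N_X(B)$ once accumulating subsets are removed. Its two original sources of evidence were flag varieties and complete intersections in projective space. It is natural to combine the two and to ask about a flag variety cut by one equation.

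We consider two families of flag varieties $Y$. The first is the Grassmannian $\Gr(k,n)$, with $2\le k\le n-2$, in its Pl\"ucker embedding. The second is the spinor variety $\OG_n$, with $n\ge4$. This parametrises one family of maximal isotropic subspaces of the split quadratic space $\Q^{2n}$, and is embedded in $\mathbb P(\bigwedge^{\rm even}\Q^n)$. The index of $Y$ is $\iota=n$ in the first case and $\iota=2n-2$ in the second, and by \cite{Schmidt,FMT} there is a constant $c_Y>0$ with
\begin{equation}\label{amb}
N_Y(B)\sim c_YB^\iota .
\end{equation}

Let $\ell\ne0$ be a linear form with integer coefficients, and let $X\subset Y$ be given by $\ell=0$. The expected constant for $X$ is as follows. For a place $v$ of $\Q$ let $|\xi|_v$ be the Euclidean norm if $v=\infty$ and the maximum norm otherwise. Then $\|\ell\|_v=|\ell(\xi)|_v/|\xi|_v$ is a function on $Y(\Q_v)$. Let $\nu_v$ be the probability measure on $Y(\Q_v)$ which is invariant under the norm-preserving elements of $\mathrm{SL}_n(\Q_v)$, respectively $\mathrm{Spin}_{2n}(\Q_v)$. With $G(\eta)=\nu_\infty\{\|\ell\|_\infty\le\eta\}$, put
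\begin{equation}\label{const}
\sigma_\infty=\lim_{\eta\to0}\frac{G(\eta)}{2\eta},\qquad
\sigma_p=\lim_{j\to\infty}p^j\nu_p\{\|\ell\|_p\le p^{-j}\},\qquad
c_X=\frac{\iota}{\iota-1}\,c_Y\prod_v\sigma_v .
\end{equation}
If $X$ is smooth, then $c_X$ is Peyre's constant. Indeed, $c_Y$ is Peyre's constant for $Y$ by \cite[\S6]{Peyre}. The Picard group of $X$ is generated by $\mathcal O(1)$, and its index is $\iota-1$. Finally, adjunction shows that the local Tamagawa volume of $X$ is $\sigma_v$ times that of $Y$.

Table \ref{known} lists the earlier results closest to this problem.

\begin{table}[htbp]
\caption{Related counting results}\label{known}
\begin{tabular}{|c|c|c|}
\hline
Variety & Conditions & Author(s)\\
\hline
Grassmannians & none & Schmidt \cite{Schmidt}\\
Flag varieties & none & Franke, Manin \& Tschinkel \cite{FMT}\\
Schubert varieties & in Grassmannians & Thunder \cite{Thunder}\\
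One form of degree $k$ & $\operatorname{codim}\mathrm{Sing}>(k-1)2^k$ & Birch \cite{Birch}\\
Bihomogeneous forms & many variables & Schindler \cite{Schindler}\\
Trilinear forms & many variables & Mignot \cite{Mignot}\\
Multihomogeneous forms & diagonal, many variables & Blomer \& Br\"udern \cite{BB}\\
\hline
\end{tabular}
\end{table}

A few hyperplane sections, such as those of $\Gr(2,n)$, have a large group of automorphisms. For recent work on varieties with a dense orbit, see \cite{Equiv}. In general no such group is available. A hyperplane section of $\Gr(k,n)$ consists of the $k$-planes on which an alternating form $\omega(x_1,\dots,x_k)$ vanishes. Birch's theorem cannot apply to $\omega$ unless $n>(k-1)2^{k-1}$, and even then it counts bases rather than subspaces. For spinor varieties there is no comparable description by a single equation. As far as we know, Manin's conjecture was open for the general hyperplane section in both families, outside the cases with a dense orbit.

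We settle it for all values of the parameters. Given $\omega$, define
$$\cK=\{v\in\Q^n:\omega(v,\cdot,\dots,\cdot)=0\},\qquad \cL=\{u\in(\Q^n)^*:u\wedge\omega=0\}.$$
Let $Z\subset X$ be the set of $k$-planes which meet $\cK$ non-trivially or are annihilated by a non-zero element of $\cL$. We call $\omega$ \emph{decomposable} if it is a wedge product of linear forms.

\begin{thm}\label{grass}
Let $X\subset\Gr(k,n)$ be defined by a form $\omega$ which is not decomposable. Then $Z$ is a proper closed subset of $X$, and for some $\delta>0$ we have
$$N_{X\setminus Z}(B)=c_XB^{n-1}+O(B^{n-1-\delta}).$$
\end{thm}

\begin{thm}\label{spin}
For every hyperplane section $X$ of $\OG_n$ we have
$$N_X(B)\sim c_XB^{2n-3}.$$
\end{thm}

In both theorems it is part of the assertion that the limits and the product in \eqref{const} converge, and that $c_X>0$. The set $Z$ has to be removed whenever it is non-empty, and it is empty if $X$ is smooth and $3\le k\le n-3$ (see Observation \ref{exc}). A decomposable form defines a Schubert divisor. This is singular and has class group of rank two, so that a different formula is expected, and we do not treat it.

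Let us describe the main difficulty in Theorem \ref{grass}. Fix $x_1,\dots,x_{k-1}$ of size $P$, and consider the linear form
$$y=\omega(x_1,\dots,x_{k-1},\cdot).$$
If $y\ne0$, the solutions $x_k$ form a lattice of determinant $h(y)$, which is typically about $P^{k-1}$. We must show that unusually small values of $h(y)$ do not affect the mean of $1/h(y)$. This is the content of the following estimate.

\begin{thm}\label{key}
Suppose that $\omega$ is not decomposable. Choose $x_1,\dots,x_{k-1}$ independently and uniformly from $\Z^n\cap[-P,P]^n$, where $P\ge1$, and put $H=P^{k-1}$. Then
\begin{enumerate}[label=(\roman*)]
\item $\Pr(y=0)\ll P^{-k-1+\eps}$;
\item $\Pr(y\ne0,\ h(y)\le U)\ll P^\eps\big((U/H)^{3/2}+H^{-1}\big)$ for all $U>0$.
\end{enumerate}
\end{thm}

The point is that $\omega$ is linear in each column of the matrix $(x_1,\dots,x_k)$, and also affine in each row. Discarding the constant part of an affine condition can only make it more likely, up to a bounded factor. Doing this row by row replaces $\omega$ by an explicit model, at no cost in the exponent. Over finite fields, monotonicity of this kind is familiar from the theory of analytic rank \cite{Lovett}. For spinor varieties we apply the same device to a theta series, using the positivity of the Fourier transform of a Gaussian, and then use the circle method.

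Section \ref{prelim} collects the tools that we need. Theorem \ref{key} is proved in \S\ref{contr}, and Theorem \ref{grass} is deduced in \S\ref{boxes} and \S\ref{endgr}. Theorem \ref{spin} occupies \S\ref{pure}, \S\ref{expsums} and \S\ref{endsp}.

\section{Preliminaries}\label{prelim}

Implied constants may depend on $n$, $\ell$ and $\eps$, and the small number $\eps>0$ may change from line to line. We write $e(t)=\exp(2\pi it)$, and $\cB_m(P)=\Z^m\cap[-P,P]^m$ for $P\ge1$. The maximum norm on $\R^m$ is denoted by $|\cdot|_{\max}$.

Let $L$ be a lattice of rank $r$ in a normed space, and let $N_L(P)$ count its points of norm at most $P$. In the Euclidean case, if $\lambda_1\le\dots\le\lambda_r$ are the successive minima, we have the standard estimates
\begin{equation}\label{mink}
\det L\asymp\lambda_1\cdots\lambda_r,\qquad N_L(P)\asymp\prod_{i\le r}(1+P/\lambda_i).
\end{equation}
In particular $N_L(P)\ll P^r/\det L$ when $\lambda_r\ll P$.

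\begin{lemma}\label{latt}
Let $0<P'\le P$.
\begin{enumerate}[label=(\roman*)]
\item A subset of a coset of $L$ with diameter at most $2P$ has at most $(5P/P')^rN_L(P')$ elements.
\item Let the norm be Euclidean and let $r\ge1$. Suppose that $f$ is supported in the ball of radius $P$ about $0$, that $|f|\le1$, and that $f$ has Lipschitz constant $A/P$ with $A\ge1$. Then
$$\sum_{x\in L}f(x)=\frac1{\det L}\int_{L\otimes\R}f+O\big(A(P/P')^{r-1}N_L(P')\big).$$
\end{enumerate}
\end{lemma}
\begin{proof}
For (i), take a maximal subset whose points are more than $P'$ apart. By comparing volumes it has at most $(1+4P/P')^r$ points, and every element lies within $P'$ of one of them.

For (ii), it suffices by \eqref{mink} to bound the error by $O(A\prod_{i<r}(1+P/\lambda_i))$. If $\lambda_r>P$, both the sum and the main term satisfy this bound. Otherwise we tile by fundamental cells of diameter $O(\lambda_r)$. There are $O(P^r/\det L)$ cells meeting the support, and each contributes an error $O(A\lambda_r/P)$.
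\end{proof}

Let $M$ be an integer matrix with $m$ columns, let $b$ be an integer vector, and let $q\ge1$ and $T>0$. Applying (i) with the norm $\max(|r|_{\max}/P,|Mr|_{\max}/T)$ gives
\begin{multline}\label{hom}
\#\{r\in\cB_m(P):q\mid Mr+b,\ |Mr+b|_{\max}\le T\}\\
\le5^m\#\{r\in\cB_m(P):q\mid Mr,\ |Mr|_{\max}\le T\}.
\end{multline}
The case $T=1/2$ compares the equations $Mr+b=0$ and $Mr=0$.

The height of a subspace $S\subset\Q^m$ is $h(S)=\det(S\cap\Z^m)$. If $S$ has dimension $j$ and is spanned by vectors in $\cB_m(P)$, put $D(S)=P^j/h(S)$. Then $1\ll D(S)\le P^j$, and each translate of $S$ contains $O(D(S))$ points of $\cB_m(P)$. The next argument is the one used by Katznelson \cite{Katz} to count matrices of given rank.

\begin{lemma}\label{rank}
Let $0\le j\le a\le m$ with $j<m$. Let $S$ be the span of $a$ independent uniform elements of $\cB_m(P)$. Then
$$\Pr(\dim S=j)\ll\E\big[1_{\dim S=j}D(S)^{m-a}\big]\ll P^{-m(a-j)+\eps}.$$
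\end{lemma}
\begin{proof}
A given $S$ occurs with probability $O((D(S)/P^m)^a)$. By \cite{Schmidt} there are $O(U^m)$ subspaces of height at most $U$. Summing dyadically gives $\sum_SD(S)^m\ll P^{jm+\eps}$.
\end{proof}

\begin{lemma}\label{alt}
Let $\theta\neq0$ be an integral alternating $m$-form on $\Z^n$, and let $b\in\Z$. For independent uniform $x_i\in\cB_n(P)$ we have
$$\Pr(\theta(x_1,\dots,x_m)=b)\ll P^{-m+\eps},$$
uniformly in $\theta$ and $b$.
\end{lemma}
\begin{proof}
The rows $r_1,\dots,r_n$ of the matrix $(x_1,\dots,x_m)$ are independent and uniform in $\cB_m(P)$, and $\theta=\sum_{|J|=m}c_J\det(r_j)_{j\in J}$. Choose $J$ with $c_J\ne0$, and apply \eqref{hom} to $r_j$ for each $j\in J$ in turn. Each step deletes the terms not involving $r_j$. We arrive at the equation $\det(r_j)_{j\in J}=0$, to which Lemma \ref{rank} applies.
\end{proof}

We need two further facts about $Y$. The first is the equidistribution of its rational points \cite[\S6]{Peyre}: for every continuous function $f$ on $\prod_vY(\Q_v)$,
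\begin{equation}\label{equi}
\lim_{B\to\infty}B^{-\iota}\sum_{x\in Y(\Q),\ h(x)\le B}f(x)=c_Y\int f\,d\nu,\qquad \nu=\prod_v\nu_v .
\end{equation}

The second concerns Grassmannians. For $\bu=(u_1,\dots,u_k)\in(\R^n)^k$ put $\Delta(\bu)=|u_1\wedge\dots\wedge u_k|$. Let
$$\zeta_k(s)=\zeta(s)\zeta(s-1)\cdots\zeta(s-k+1)=\sum_{d\ge1}a(d)d^{-s},$$
so that $a(d)$ is the number of subgroups of index $d$ in $\Z^k$. Schmidt's constant \cite{Schmidt} is
$$c_Y=\frac1n\binom nk\frac{V_n\cdots V_{n-k+1}}{V_1\cdots V_k}\cdot\frac{\zeta(2)\cdots\zeta(k)}{\zeta_k(n)},$$
where $V_i$ is the volume of the unit ball in $\R^i$. In view of the volume formula for $\mathrm{SL}_k(\R)/\mathrm{SL}_k(\Z)$ in \cite{Siegel}, this says that
\begin{equation}\label{volume}
\vol\big(\{\bu:0<\Delta(\bu)\le t\}/\GL_k(\Z)\big)=c_Y\zeta_k(n)t^n .
\end{equation}

\begin{obs}\label{pos}
Take a rational point of $Y$ with $\ell\ne0$, and a line in $Y$ through it defined over $\Q$. On this line $\ell$ has a simple rational zero. By the implicit function theorem at that zero, the quantities whose limits define the $\sigma_v$ have positive lower limits.
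\end{obs}

\begin{obs}\label{exc}
Let $\omega$ be non-decomposable. A $k$-form in $k+1$ variables is decomposable, and so is a $k$-form with $k-1$ independent linear factors. Hence
$$\dim\cK\le n-k-2,\qquad\dim\cL\le k-2,$$
and $Z$ has codimension at least $3$ in $Y$. If $Z\ne\emptyset$, it contains a copy of $\Gr(k-1,n-1)$ or $\Gr(k,n-1)$, so that $N_Z(B)\gg B^{n-1}$.

Suppose that $k\ge3$ and $0\ne v\in\cK$. Any $3$-form $\theta$ on $\mathbb C^d$ with $d\ge4$ satisfies $\theta(x,x',\cdot)=0$ for some independent $x,x'$. Indeed, $\theta(x,\cdot,\cdot)$ is degenerate on $\mathbb C^d/\mathbb Cx$ if $d$ is even, and its Pfaffian has degree $(d-3)/2>0$ in $x$ if $d$ is odd. Applying this to a contraction of $\omega$, we find $x_1,\dots,x_{k-1}$, independent modulo $v$, with $y=0$. Together with $v$ they span a singular point of $X$. By duality, $X$ is also singular if $n-k\ge3$ and $\cL\ne0$.
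\end{obs}

\section{Contractions of an alternating form}\label{contr}

In this section we prove Theorem \ref{key}. Put $m=k-1$. A $k$-form is decomposable if all its contractions with $k-2$ vectors are decomposable \cite[Theorem 1]{EM}. Hence some rational contraction of $\omega$ is a $2$-form of rank $R\ge4$. We may therefore choose a basis $\be_1,\dots,\be_n$ of $\Q^n$ in which the terms of $\omega$ involving all of $\be_1^*,\dots,\be_{k-2}^*$ add up to
$$\omega^\circ=c\,\be_1^*\wedge\dots\wedge\be_{k-2}^*\wedge\sum_{b=1}^{R/2}\be^*_{k+2b-3}\wedge\be^*_{k+2b-2},\qquad c\ne0 .$$
After scaling, the new basis generates a lattice containing $\Z^n$, and $\omega$ has integer coefficients. The old box lies in a new box of side $O(P)$, and heights change by bounded factors. So we may assume that the $\be_i$ form the standard basis.

Let $r_1,\dots,r_n\in\cB_m(P)$ be the rows of $(x_1,\dots,x_m)$. For a $k$-form $\theta$ write $y_\theta=\theta(x_1,\dots,x_m,\cdot)$.

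\begin{lemma}\label{model}
It suffices to prove Theorem \ref{key} for $\omega=\omega^\circ$.
\end{lemma}
\begin{proof}
We pass from $\omega$ to $\omega^\circ$ in $k-2$ steps. The $j$th step replaces the current form $\theta$ by the sum $\theta'\ne0$ of its terms involving $\be_j^*$. The vectors $y_\theta$ and $y_{\theta'}$ have the same $j$th coordinate $y_j$. It is a non-zero alternating form in $x_1,\dots,x_m$, and it does not depend on $r_j$. When the other rows are fixed, the remaining coordinates of $y_\theta$ and $y_{\theta'}$ have the shape $Mr_j+b$ and $Mr_j$ respectively. Thus \eqref{hom} gives $\Pr(y_\theta=0)\ll\Pr(y_{\theta'}=0)$, which deals with (i).

For (ii), let $\mathcal E(\theta)$ be the event that $|y_\theta|_{\max}\le2QU$ and that some integer $q\ge Q$ divides $y_\theta$. Fix all rows but $r_j$. If $y_j\ne0$, then $q$ is one of the $O(P^\eps)$ divisors of $y_j$, and we apply \eqref{hom} to each of them. Using Lemma \ref{alt} for the event $y_j=0$, we obtain
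$$\Pr\mathcal E(\theta)\ll P^\eps\big(\Pr\mathcal E(\theta')+H^{-1}\big).$$
If $y_\omega\ne0$ and $h(y_\omega)\le U$, then $\mathcal E(\omega)$ holds for one of $O(\log2P)$ powers of two $Q$. On the other hand, $\mathcal E(\omega^\circ)$ implies that $y_{\omega^\circ}$ vanishes or has height at most $2nU$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{key}]
We take $\omega=\omega^\circ$, and we may assume that $U\le H$. If $k=2$, then up to signs and the factor $c$ the vector $y$ consists of $R$ coordinates of $x_1$. The two probabilities are then $O(P^{-R})$ and $O((U/P)^{R-1})$, which suffices.

Now let $m\ge2$, and write $u_b=r_{m-1+b}$ for $1\le b\le R$. Up to signs and the factor $c$, the non-trivial coordinates of $y$ are
\begin{align}
&\det(r_1,\dots,r_{m-1},u_b)&&(1\le b\le R),\label{ya}\\
&\sum_{b\le R/2}\det(r_1,\dots,\widehat{r_i},\dots,r_{m-1},u_{2b-1},u_{2b})&&(1\le i\le m-1).\label{yb}
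\end{align}
Let $S$ be the span of $r_1,\dots,r_{m-1}$, and put $D=D(S)$.

We first prove (i), using Lemma \ref{rank} in three cases. The probability that $\dim S\le m-3$ is $O(P^{-2m+\eps})$. The probability that $\dim S=m-2$ is $O(P^{-m+\eps})$. In that case one of the expressions \eqref{yb} is a non-zero alternating form in $u_1,u_2$ plus terms independent of them, and by Lemma \ref{alt} it vanishes with conditional probability $O(P^{-2+\eps})$. Finally, if $\dim S=m-1$, then $y=0$ forces every $u_b$ into $S$. Since $D\le H/P$, we have
\begin{equation}\label{tzero}
\Pr(\dim S=m-1,\ u_1,\dots,u_R\in S)\ll\E\big[1_{\dim S=m-1}(D/H)^4\big]\ll P^{-m-3+\eps}.
\end{equation}
All three contributions are $O(P^{-m-2+\eps})$, as required.

For (ii) we may assume that $\dim S=m-1$, at a cost of $O(P^\eps/H)$. Fix $r_1,\dots,r_{m-1}$. Let $S'$ be the span of $r_1,\dots,r_{m-2}$, and put $D'=D(S')$ and $K=D/D'$. Choose a basis $s,t$ for the integral linear forms vanishing on $S'$, with $\ker t=S$. Then $|t|=h(S)$, and for $v\in S$ we have
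$$|s(v)|=\operatorname{dist}(v,S')\,h(S')/h(S)\le K|v|/P .$$
Put $a=s(r_{m-1})$, $\bs=(s(u_b))_{b\le R}$ and $\bt=(t(u_b))_{b\le R}$. It follows that $0<|a|\ll K$ and $|\bt|\ll H/D$, and that for given $\bt$ the vector $\bs$ lies in a cube of side $O(K)$. Each value of $(\bs,\bt)$ has probability $O((D'/H)^R)$.

By \eqref{tzero} we may discard the case $\bt=0$. Let $\bt'$ be the primitive vector in the direction of $(t_2,-t_1,\dots,t_R,-t_{R-1})$. The $2$-form $\det(r_1,\dots,r_{m-2},\cdot,\cdot)$ is a non-zero multiple of $s\wedge t$. So, up to signs and order, the coordinates \eqref{ya} together with the coordinate \eqref{yb} for $i=m-1$ are proportional to $(a\bt',\bs\cdot\bt')$. Deleting coordinates does not increase the height. Hence $h(y)\le U$ implies that, with $d=\gcd(a,\bs\cdot\bt')$,
$$|\bt'|\le U,\qquad d\mid\bs\cdot\bt',\qquad|\bs\cdot\bt'|\le dU .$$

Suppose that $V\le|\bt'|<2V$, where $V\le U$ and $V\ll H/D$. There are $O(V^{R-1}H/D)$ choices for $\bt$, and $O(P^\eps)$ choices for $d\mid a$. The vector $\bs$ lies in the intersection of a cube of side $O(K)$ with a slab of thickness $O(dU/V)$. Since $d\ll K$, this region meets $O((K/d)^{R-1}U/V)$ cells of the grid $d\Z^R$. As $\bt'$ is primitive, each cell contains $d^{R-1}$ solutions of $d\mid\bs\cdot\bt'$. The conditional probability is therefore
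\begin{align*}
&\ll P^\eps\,\frac{V^{R-1}H}{D}\cdot\frac{K^{R-1}U}{V}\cdot\Big(\frac{D'}H\Big)^R\\
&=P^\eps\,\frac{UD'}H\Big(\frac{VD}H\Big)^{R-2}\ll P^\eps\Big(\frac UH\Big)^{3/2}D'D^{1/2}.
\end{align*}
On the event $\dim S=m-1$, both $D'^2$ and $D$ have expectation $O(P^\eps)$, by Lemma \ref{rank}. Part (ii) follows from Cauchy's inequality on summing over dyadic $V$.
\end{proof}

\section{Counting zeros in boxes}\label{boxes}

We return to the original coordinates, with $\omega$ not decomposable. Write $\bx=(\bz,x_k)$, where $\bz=(x_1,\dots,x_{k-1})$, so that $y=y(\bz)$.

\begin{lemma}\label{upper}
Let the $x_i$ be independent and uniform in $\cB_n(P_i)$, where $P_i\ge P\ge1$. Then
$$\Pr(\omega(\bx)=0)\ll P^\eps\big((P_1\cdots P_k)^{-1}+P^{-k-1}\big).$$
\end{lemma}
\begin{proof}
The condition $y=0$ defines a subgroup in each vector separately. By Lemma \ref{latt}(i), its probability is at most a constant times its probability when every $P_i$ equals $P$. The latter is $O(P^{-k-1+\eps})$ by Theorem \ref{key}(i).

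If $y\ne0$, the solutions $x_k$ form a lattice of rank $n-1$. So Lemma \ref{latt}(i) gives
$$\Pr\nolimits_{P_1,\dots,P_k}(\omega=0)\ll\frac P{P_k}\Pr\nolimits_{P_1,\dots,P_{k-1},P}(\omega=0)+P^{-k-1+\eps}.$$
We repeat this for the other vectors, and finish with Lemma \ref{alt}.
\end{proof}

\begin{lemma}\label{tail}
In the setting of Theorem \ref{key}, for $Q\gg1$ we have
$$\E\Big[\frac H{h(y)}\,1_{y\notin\cL,\ h(y)\le H/Q}\Big]\ll P^\eps\big(Q^{-1/2}+P^{-1/(n+1)}\big).$$
\end{lemma}
\begin{proof}
The range $h(y)>P^{1/(n+1)}$ is handled by summing Theorem \ref{key}(ii) dyadically. In the remaining range, $y$ is a non-zero multiple of one of $O(P^{n/(n+1)})$ primitive forms $u\notin\cL$. Fix $u$. Since $y(x_i)=0$, all of $x_1,\dots,x_{k-1}$ lie in $\ker u$. Since $u\wedge\omega\ne0$, there is an $x\in\ker u$ such that the polynomial $\omega(\cdot,x)$ is not identically zero on $(\ker u)^{k-1}$. This polynomial vanishes at $\bz$. Parametrising $\ker u$ by $n-1$ of the coordinates, we find $O(P^{(n-1)(k-1)-1})$ possibilities for $\bz$, uniformly in $u$. Thus each $u$ occurs with probability $O(1/(HP))$, which suffices.
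\end{proof}

Let $\rho(q)$ be the proportion of $\bz$ modulo $q$ with $q\mid y$. For a continuous function $w$ of compact support on $(\R^n)^k$, define
$$\mathfrak S=\sum_{q\ge1}\varphi(q)\rho(q),\qquad
\Phi(\bz)=\frac1{|y|}\int_{\ker y}w(\bz,x)\,dx,\qquad
\mathfrak J(w)=\int\Phi(\bz)\,d\bz .$$
To see that these converge, let $Q\ge2$ and apply Theorem \ref{key} with $P=Q^2$. For $q\le2Q$ we have $\rho(q)\ll\Pr(q\mid y)$, so the divisor bound gives $\sum_{Q<q\le2Q}\rho(q)\ll Q^{-3/2+\eps}$. Rounding $P\bz$ to an integer point shows in the same way that the set of $\bz\in[-1,1]^{n(k-1)}$ with $|y|\le1/Q$ has volume $O(Q^{-3/2+\eps})$. Hence
\begin{equation}\label{tails}
\sum_{q>Q}\varphi(q)\rho(q)\ll Q^{-1/2+\eps},\qquad
\int_{|\bz|_{\max}\le1,\ |y|\le2/Q}\frac{d\bz}{|y|}\ll Q^{-1/2+\eps}.
\end{equation}

\begin{prop}\label{count}
There is a $\delta>0$ with the following property. Let $w$ be supported in $[-1,1]^{nk}$, with $|w|\le1$ and with Lipschitz constant $A\ge1$. Then
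$$\sum_{\substack{\bx\in(\Z^n)^k\\ \omega(\bx)=0,\ y\notin\cL}}w(\bx/P)=\mathfrak S\,\mathfrak J(w)P^{k(n-1)}+O(AP^{k(n-1)-\delta}).$$
\end{prop}
\begin{proof}
We sum over $x_k$ by Lemma \ref{latt}(ii), with $P'=P^{1-1/k}$. The lattice has rank $n-1$ and determinant $|y|/\gcd(y)$. By Lemma \ref{upper} for the sides $P,\dots,P,P'$, the errors add up to
$$\ll A(P/P')^{n-2}\cdot P^{n(k-1)}P'^{\,n}\cdot P^{1-k+\eps}P'^{-1}=AP^{k(n-1)-1/k+\eps}.$$
The main terms add up to
\begin{equation}\label{mainsum}
P^{n-k}\sum_{\bz:\ y\notin\cL}\gcd(y)\,\Phi(\bz/P),
\end{equation}
and each summand here is $O(H/h(y))$.

Let $\chi$ be the function which is $0$ on $[0,1]$, linear on $[1,2]$ and $1$ on $[2,\infty)$. Put
$$g_Q(y)=\sum_{q\mid y,\ q\le Q}\varphi(q),\qquad\Phi_Q(\bz)=\chi(Q|y(\bz)|)\,\Phi(\bz),$$
with $\Phi_Q=0$ where $y=0$. For $y\ne0$, the product $g_Q(y)\Phi_Q(\bz/P)$ is no larger in modulus than the summand in \eqref{mainsum}, and the two agree unless $h(y)\ll H/Q$. Lemma \ref{tail} thus allows us to replace one by the other.

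The new summand is always $O(Q^3)$. The values of $y$ span a space of dimension $n-\dim\cK>\dim\cL$, so $\Pr(y\in\cL)\ll1/P$. We may therefore also drop the condition $y\notin\cL$.

By rotating the hyperplane of integration, one sees that $\Phi_Q$ has Lipschitz constant $O(AQ^2)$. Comparing the sum over each residue class with an integral gives, for $q\le Q\le P$,
$$\sum_{\bz:\ q\mid y}\Phi_Q(\bz/P)=\rho(q)P^{n(k-1)}\Big(\int\Phi_Q+O(AQ^3/P)\Big).$$
Together with \eqref{tails}, this shows that \eqref{mainsum} equals $P^{k(n-1)}$ times
$$\mathfrak S\,\mathfrak J(w)+O\big(P^\eps Q^{-1/2}+P^{\eps-1/(n+1)}+AQ^5/P\big).$$
We take $Q=P^{1/6}$.
\end{proof}

\section{End of the proof for Grassmannians}\label{endgr}

Call a subgroup $\Gamma\subset\Z^n$ of rank $k$, not necessarily primitive, \emph{admissible} if its span lies in $X\setminus Z$. Let $M(B)$ be the number of admissible $\Gamma$ with $\det\Gamma\le B$. We begin by removing those with no basis of nearly equal vectors.

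\begin{lemma}\label{skew}
For $T\ge1$, the number of admissible $\Gamma$ with $\det\Gamma\asymp B$ and $\lambda_k\gg T\lambda_1$ is
$$\ll B^{n-1+\eps}\big(T^{-1}+B^{-1/(k(k+1))}\big).$$
\end{lemma}
\begin{proof}
We may suppose that $P_i\le\lambda_i<2P_i$ for given powers of two $P_1\le\dots\le P_k$. Then $\prod P_i\asymp B$, and $\Gamma$ has a basis with $|x_i|\ll P_i$. Adding to each $x_j$ multiples of the earlier vectors produces $\gg\prod_{i<j}P_j/P_i$ such bases. Moreover
$$\prod_{i<j}\frac{P_i}{P_j}\ll\frac{P_1^k}B\cdot\frac{P_2}{P_k}.$$
So the number of $\Gamma$ is $O(B^{n-1}P_1^k\,\Pi\,P_2/P_k)$, where $\Pi$ is the probability that $\omega(\bx)=0$ and $x_1\notin\cK$, for boxes with sides of order $P_i$.

By Lemma \ref{upper} this number is $O(B^{n-1+\eps}(P_1^k/B+1/P_1))$, and $P_1^k/B\ll P_1/P_k\ll1/T$. This suffices if $P_1\ge B^{1/(k(k+1))}$. Otherwise we note that for $x_1\notin\cK$ the polynomial $\omega(x_1,\cdot,\dots,\cdot)$ is non-zero, so that $\Pi\ll1/P_2$. As $P_k\gg B^{1/k}$, the number of $\Gamma$ is then $O(B^{n-1-1/k}P_1^k)$, which again suffices.
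\end{proof}

\begin{proof}[Proof of Theorem \ref{grass}]
Let $B$ be large, and let $T$ be a small positive power of $B$. Choose functions $0\le f_-\le1_{(1/2,1]}\le f_+\le1$, with Lipschitz constant $O(T)$, which agree except within $1/T$ of the points $1/2$ and $1$. For $\bu\in(\R^n)^k$ with $\Delta(\bu)>0$ put
\begin{gather*}
\psi(\bu)=1-\chi(2|\bu|/T),\qquad\Psi(\bu)=\sum_{g\in\GL_k(\Z)}\psi(\bu g),\\
W_\pm(\bu)=\frac{f_\pm(\Delta(\bu))\,\psi(\bu)}{\max(1,\Psi(\bu))},
\end{gather*}
and put $W_\pm=0$ elsewhere. If $|\bu|\le2T$ and $\Delta(\bu)\ge1/8$, Cramer's rule shows that only matrices $g$ with entries $T^{O(1)}$ contribute to $\Psi$. Hence $W_\pm$ has Lipschitz constant $T^{O(1)}$.

The sum of $W_\pm$ over all bases of a lattice is $f_\pm(\Delta)\min(1,\Psi)$. If $\Delta\asymp1$, the last factor equals $1$ unless $\lambda_k\gg T\lambda_1$. Let $\Sigma_\pm$ be the sum of $W_\pm(\bx/B^{1/k})$ over all bases $\bx$ of admissible lattices. Then
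$$\Sigma_-\le M(B)-M(B/2)\le\Sigma_++O(B^{n-1+\eps}/T),$$
by Lemma \ref{skew}.

Put $P=TB^{1/k}$. Suppose that the $x_i$ are independent, with $\omega(\bx)=0$ and $y\ne0$. If $y\in\cL$, then their span is annihilated by a non-zero element of $\cL$, namely $y$. Conversely, if the span is annihilated by $0\ne u\in\cL$, then writing $\omega=u\wedge\omega'$ shows that $y$ is a multiple of $u$. Thus admissibility is equivalent to $y\notin\cL$, unless $y=0$ or the $x_i$ are dependent modulo $\cK$. By Theorem \ref{key}(i), and by Lemma \ref{rank} in dimension $n-\dim\cK\ge k+2$, there are $O(P^{nk-k-1+\eps})$ such exceptions. Proposition \ref{count} with $w(\bu)=W_\pm(T\bu)$ now yields
$$\Sigma_\pm=\mathfrak S\,\mathfrak J(W_\pm)B^{n-1}+O(T^{O(1)}B^{n-1-\delta})$$
for some $\delta>0$.

We next compute the singular integral. Since $W_\pm$ is invariant under $\mathrm O(n)$,
$$\frac1{2\eta}\int_{|\omega(\bu)|\le\eta\Delta(\bu)}\frac{W_\pm(\bu)}{\Delta(\bu)}\,d\bu=\frac{G(\eta)}{2\eta}\int\frac{W_\pm(\bu)}{\Delta(\bu)}\,d\bu .$$
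Integrate first over $u_k$ on the left. The result is $O_T(1/|y|)$, which is locally integrable by \eqref{tails}. By dominated convergence, the left side tends to $\mathfrak J(W_\pm)$ as $\eta\to0$. Hence $\sigma_\infty$ exists, and $\mathfrak J(W_\pm)=\sigma_\infty\int W_\pm/\Delta$.

A lattice with $\Delta\asymp1$ and $\Psi<1$ has $\lambda_1^k\ll1/T$. By Siegel's mean value theorem \cite{Siegel}, such lattices form a proportion $O(1/T)$ of those with given span and determinant. Unfolding and using \eqref{volume}, we find that
$$\mathfrak J(W_\pm)=\sigma_\infty c_Y\zeta_k(n)\int_{1/2}^1nt^{n-2}\,dt+O(1/T).$$
Taking $T$ to be a sufficiently small power of $B$ and summing dyadically, we obtain
$$M(B)=\frac n{n-1}c_Y\zeta_k(n)\sigma_\infty\mathfrak S\,B^{n-1}+O(B^{n-1-\delta})$$
for some $\delta\in(0,1)$.

Now $M(B)=\sum_da(d)N_{X\setminus Z}(B/d)$. The Dirichlet series of $1/\zeta_k(s)$ converges absolutely for $s>k$, and $n-1-\delta>k$. Inverting this relation proves the asymptotic formula, with the constant
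\begin{equation}\label{rawc}
\frac n{n-1}c_Y\sigma_\infty\mathfrak S\,\frac{\zeta_k(n)}{\zeta_k(n-1)} .
\end{equation}

It remains to identify the Euler factors of $\mathfrak S$. Integrating over $x_k$ first, we have
$$\mathfrak S_p=\sum_{j\ge0}\varphi(p^j)\rho(p^j)=\int|y|_p^{-1}\,d\bz=\lim_{j\to\infty}p^j\vol\{\bx\in(\Z_p^n)^k:p^j\mid\omega(\bx)\}.$$
By dominated convergence the limit still exists when $\bx$ is required to have rank $k$ modulo $p$. This says that $\sigma_p$ exists.

Let $\zeta_{k,p}$ be the Euler factor of $\zeta_k$. The tuples which generate a subgroup of index $p^i$ in its saturation have measure $a(p^i)p^{-in}/\zeta_{k,p}(n)$. Their spans have distribution $\nu_p$, and they satisfy $|\omega(\bx)|_p=p^{-i}\|\ell\|_p$. Summing over $i$ gives $\mathfrak S_p=\sigma_p\zeta_{k,p}(n-1)/\zeta_{k,p}(n)$. Thus $\prod_p\sigma_p$ converges absolutely, and \eqref{rawc} equals $c_X$. It is positive by Observation \ref{pos}.
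\end{proof}

\section{Pure spinors}\label{pure}

We recall some facts from \cite{Chev}. The split quadratic space $\mathbb H_j=\Q^j\oplus(\Q^j)^*$ acts on $\bigwedge\Q^j$ by exterior and interior multiplication. The annihilator of a non-zero element $s=\sum_Is_I\be_I$ is totally isotropic, and $s$ is \emph{pure} if the annihilator has dimension $j$. Every pure spinor is even or odd. Let $\cC_j$ consist of $0$ and the integral even pure spinors. These are the integer points on the cone over $\OG_j$. The estimate \eqref{amb} also holds for $\OG_2=\mathbb P^1$ and $\OG_3=\mathbb P^3$.

The operator $\be_i+\be_i^*$ preserves purity and sends $\be_I$ to $\pm\be_{I\triangle\{i\}}$. Permutations of the indices also preserve purity. Up to signs, these symmetries allow us to exchange even with odd spinors, and any coordinate with any other.

Write an element of $\bigwedge\Q^{j+1}$ as $s=s'+\be_{j+1}\wedge s''$, with $s',s''\in\bigwedge\Q^j$. If $s'\ne0$, then
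\begin{equation}\label{fib}
s\text{ is pure}\iff s'\text{ is pure and }s''\in\mathbb H_js'.
\end{equation}
When $s_\emptyset\ne0$ this follows from the description of pure spinors as multiples of exponentials of $2$-vectors. The general case follows by symmetry, as does the statement with $s'$ and $s''$ exchanged.

\begin{lemma}\label{fibre}
Let $s_0\in\bigwedge\Z^j$ be a primitive pure spinor, and let $s'$ be a non-zero multiple of it. The lattice $L(s')=\mathbb H_js'\cap\bigwedge\Z^j$ has rank $j$. It is generated by the vectors $\be_is_0$ and $\be_i^*s_0$, which have norm at most $h(s')$. Moreover $\det L(s')\asymp h(s')^{j-2}$.
\end{lemma}
\begin{proof}
The annihilator of $s_0$ modulo any prime is totally isotropic, so has dimension at most $j$. Hence the map $v\mapsto vs_0$ on $\Z^{2j}$ has rank $j$ modulo every prime, and its image is $L(s')$.

Let $\mathcal A$ be the kernel of this map, and let $v\mapsto\bar v$ exchange $\be_i$ with $\be_i^*$. The adjoint of $v$ is $\bar v$, and $v\bar v+\bar vv=|v|^2$. The Euclidean orthogonal complement of $\mathcal A$ is $\bar{\mathcal A}$, and on it we therefore have $|vs_0|=|v||s_0|$. The projection of $\Z^{2j}$ to this complement has determinant $1/h(\mathcal A)$. Thus $\det L(s')=|s_0|^j/h(\mathcal A)$. Finally $h(\mathcal A)\asymp|s_0|^2$, because the Pl\"ucker line bundle on $\OG_j$ is $\mathcal O(2)$.
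\end{proof}

Let $\pr_j$ be the projection onto the coordinates $I\subset\{1,\dots,j\}$. It maps $\cC_n$ to $\cC_j$.

\begin{lemma}\label{proj}
Let $2\le j\le n$, and let $0\ne t\in\cC_j$ with $|t|\le B$. Then
$$\#\{s\in\cC_n:|s|\le B,\ \pr_js=t\}\ll B^{2(n-j)}(B/h(t))^{j-2+\eps}.$$
\end{lemma}
\begin{proof}
We use downward induction on $j$, the case $j=n$ being clear. Put $\tilde t=\pr_{j+1}s=t+\be_{j+1}\wedge t''$, so that $h(t)\le h(\tilde t)\le B$. The integer $d=\gcd(\tilde t)$ divides $\gcd(t)\le B/h(t)$. If $h(\tilde t)\le U$, then $t''/d$ is a point of $L(t)$ of norm at most $U$. By Lemma \ref{fibre}, there are $O((B/h(t))^\eps U^jh(t)^{2-j})$ such $\tilde t$. Each $\tilde t$ with $h(\tilde t)\asymp U$ has $O(B^{2(n-j-1)}(B/U)^{j-1+\eps})$ preimages. Summing over dyadic $U\ll B$ completes the induction.
\end{proof}

For $s\in\cC_n$ put $z=z(s)=(s_\emptyset,s_{\{1,2\}},s_{\{1,3\}})$.

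\begin{lemma}\label{spcount}
Let $n\ge3$ and $B\ge1$, and let $s$ run over the elements of $\cC_n$ with $|s|\le B$.
\begin{enumerate}[label=(\roman*)]
\item There are $O(B^{2n-4+\eps})$ such $s$ with $\pr_2s=0$.
\item There are $O(B^{2n-3+\eps})$ such $s$ for which a given coordinate vanishes.
\item For $0<U\le B$ we have
$$\sum_{s:\ z\ne0,\ h(z)\le U}\frac1{h(z)}\ll B^{2n-3}(U/B)^{1/2}.$$
\end{enumerate}
\end{lemma}
\begin{proof}
For (i), suppose that $s\ne0$, and let $j\ge2$ be maximal with $\pr_js=0$. Then $\pr_{j+1}s=\be_{j+1}\wedge t''$ with $t''$ pure. By \eqref{amb} there are $O((B/D)^{2j-2}D)$ choices of $t''$ with $h(t'')\asymp B/D$. By Lemma \ref{proj} they account for $O(B^{2n-4}D^{2-j+\eps})$ values of $s$, and we sum over dyadic $D\ll B$.

For (ii) we may take the coordinate to be $s_\emptyset$. There are then $O(B)$ non-zero values of $\pr_2s$, and each has $O(B^{2n-4+\eps})$ preimages. The value $0$ is covered by (i).

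For (iii) write $t=\pr_3s=(z,s_{\{2,3\}})$. Since $\gcd(t)\mid\gcd(z)$, a given $z\ne0$ extends to $O((B/h(z))^\eps U')$ vectors $t$ with $h(t)\le U'$. We apply Lemma \ref{proj} and sum over dyadic $U'$ with $h(z)\le U'\ll B$. This shows that $z$ has $O(B^{2n-5}(B/h(z))^\eps)$ preimages. There are $O(BV^2)$ vectors $z$ with $h(z)\asymp V$, and summing over dyadic $V\ll U$ gives the result.
\end{proof}

\section{Exponential sums}\label{expsums}

From now on $n\ge4$. Put $r=n-1$, so that $\iota=2r$, and let
$$\gamma(s)=\exp(-\pi|s|^2/B^2),\qquad S_\ell(\alpha)=\sum_{s\in\cC_n}\gamma(s)\,e(\alpha\ell(s)).$$
This sum is real and is $O(B^\iota)$. We shall apply the estimates of \S\ref{pure} to sums weighted by $\gamma$, by splitting $|s|/B$ into dyadic ranges. Let $c$ be a non-zero coefficient of $\ell$, and put $\ell_0(s)=c\,s_{\{1,n\}}$.

\begin{lemma}\label{major}
We have $|S_\ell(\alpha)|\le S_{\ell_0}(\alpha)+O(B^{\iota-2})$, uniformly in $\alpha$.
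\end{lemma}
\begin{proof}
Write $s=s'+\be_n\wedge s''$ and $\ell(s)=\ell'(s')+\ell''(s'')$. The terms with $s'=0$ contribute $O(B^{\iota-2})$. For fixed $s'\ne0$, the vector $s''$ runs over $L(s')$, by \eqref{fib}. Poisson summation shows that $\sum_{s''\in L(s')}\gamma(s'')e(\alpha\ell''(s''))$ is positive. Hence
$$|S_\ell(\alpha)|\le S_{\ell''}(\alpha)+O(B^{\iota-2}).$$
The same holds with $\ell'$ in place of $\ell''$, and with any index in place of $n$. After $n$ steps we are left with a single chosen term $c\,s_I$ of $\ell$. By symmetry, the corresponding sum equals $S_{\ell_0}$.
\end{proof}

For $Q\ge|c|$, let $\mathfrak M$ be the set of $\alpha\in\R/\Z$ within $Q^3/B$ of a rational number with denominator at most $Q^3$. Let $\mathfrak m$ be its complement.

\begin{lemma}\label{minor}
There is a $\delta>0$ such that, uniformly in $Q$,
$$\int_0^1|S_\ell(\alpha)|\,d\alpha\ll B^{\iota-1},\qquad
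\int_{\mathfrak m}|S_\ell(\alpha)|\,d\alpha\ll B^{\iota-1}(Q^{-1/2}+B^{-\delta}).$$
\end{lemma}
\begin{proof}
By Lemma \ref{major} it suffices to treat $S_{\ell_0}$. By Lemma \ref{spcount}(i) we may discard the terms with $z=0$. Note that $z$ depends only on $s'$, because $n\ge4$.

Fix $s'$ with $z\ne0$, and put $s_0=s'/\gcd(s')$, $L=L(s')$ and $\Theta=|s'|/h(z)$. On the vectors $\be_1s_0$, $\be_2^*s_0$ and $\be_3^*s_0$ of $L$, the values of $\ell_0$ are, up to signs, the coordinates of $c\,z(s_0)$. So $\ell_0|_L=gy_0$, with $g$ a positive integer and $y_0$ primitive in the dual lattice $L^*$. The values of $y_0$ on these three vectors form an integer vector of norm at least $h(z)$. It follows that
\begin{equation}\label{gy}
g\le|c|\Theta,\qquad|y_0|^{-1}\ll\Theta .
\end{equation}
The lattice $L_0=L\cap\ker y_0$ has rank $r-1$ and determinant $|y_0|\det L$.

Poisson summation gives
$$\sum_{s''\in L}\gamma(s'')e(\alpha gy_0(s''))=\frac{B^r}{\det L}\sum_{u\in L^*}\exp(-\pi B^2|\alpha gy_0-u|^2).$$
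Let $E_{s'}(\alpha)$ be the contribution of the $u\in\Z y_0$, and let $F_{s'}(\alpha)$ be the rest. Both are non-negative, and
$$\int_0^1E_{s'}=\frac{B^{r-1}}{\det L_0},\qquad
\int_0^1F_{s'}=\sum_{s''\in L_0}\gamma(s'')-\frac{B^{r-1}}{\det L_0}.$$

We first treat $E_{s'}$. Taking $\alpha=0$ above shows that $B^r/\det L\le\sum_{s''\in L}\gamma(s'')$. By \eqref{gy} and Lemma \ref{spcount}(iii),
$$\sum_{s'}\gamma(s')\int_0^1E_{s'}\ll\frac1B\sum_{s:\ z\ne0}\frac{\gamma(s)|s|}{h(z)}\ll B^{\iota-1}.$$
For the same reason, the terms with $h(z)\le B/Q$ or $|s'|>QB$ contribute $O(B^{\iota-1}Q^{-1/2})$. For all other terms we have $\Theta\le Q^2$. By \eqref{gy}, the function $E_{s'}$ is then a sum of Gaussians of width $O(Q^2/B)$, centred at fractions with denominator $g\le Q^3$. So only a proportion $O(1/Q)$ of its integral comes from $\mathfrak m$.

We turn to $F_{s'}$. Split $\gamma$ by a Lipschitz dyadic partition of unity, and apply Lemma \ref{latt}(ii) to each piece. For $1\le T\le B$ this gives
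$$\int_0^1F_{s'}\ll T^{r-2}N_{L_0}(B/T).$$
The sum $\sum_{s'}\gamma(s')N_{L_0}(B/T)$ runs over pairs $(s',s'')$ with $|s''|\le B/T$ and $s''_{\{1\}}=0$, and we reverse the order of summation. The term $s''=0$ contributes $O(B^{2r-2})$. If $s''\ne0$, then $s'\in L(s'')$, and the sum over $s'$ is $O(B^rh(s'')^{2-r})$ by Lemma \ref{fibre}. By Lemma \ref{spcount}(ii), with $r$ in place of $n$, there are $O(V^{2r-3+\eps}B/(TV))$ vectors $s''$ with $h(s'')\asymp V$. Summing over dyadic $V\ll B/T$, we obtain
$$\sum_{s'}\gamma(s')\int_0^1F_{s'}\ll B^{2r-2}T^{r-2}+B^{2r-1+\eps}T^{-1}.$$
The choice $T=B^{1/(r-1)}$ completes the proof.
\end{proof}

\section{End of the proof for spinor varieties}\label{endsp}

We use Karamata's theorem \cite[Theorem 1.7.1]{BGT} in the following form. Let $F$ be non-decreasing on $[0,\infty)$, and let $a,C>0$. If $\int\exp(-\lambda x)\,dF(x)\sim C\int\exp(-\lambda x)\,d(x^a)$ as $\lambda\to0^+$, then $F(x)\sim Cx^a$ as $x\to\infty$.

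\begin{proof}[Proof of Theorem \ref{spin}]
Write each non-zero $s\in\cC_n$ as $ds_0$, with $d\ge1$ and $s_0$ primitive. The Ramanujan sum $c_q(d\ell(s_0))$ depends only on $d$ and on the numbers $\|\ell\|_p$ for $p\mid q$. It thus defines a continuous function $c_q(d\ell)$ on $\prod_vY(\Q_v)$. Put
\begin{align*}
A(q)&=\frac1{\zeta(\iota)}\sum_{d\ge1}d^{-\iota}\int c_q(d\ell)\,d\nu,\\
I(\beta)&=\int_0^\infty\!\!\int\exp(-\pi t^2)\cos(2\pi\beta t\|\ell\|_\infty)\,d\nu_\infty\,d(t^\iota).
\end{align*}
The function $A$ is multiplicative. For fixed $q$ and $\beta$, it follows from \eqref{equi} that
$$\lim_{B\to\infty}B^{-\iota}\sum_{\substack{a\bmod q\\(a,q)=1}}S_\ell\Big(\frac aq+\frac\beta B\Big)=2c_Y\zeta(\iota)A(q)I(\beta),$$
and the convergence is bounded in $\beta$. For fixed $Q$ and large $B$, the arcs making up $\mathfrak M$ are disjoint. The first bound of Lemma \ref{minor} therefore gives
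$$\sum_{q\le Q^3}|A(q)|\int_{|\beta|\le Q^3}|I(\beta)|\,d\beta\ll1.$$
So both the series and the integral converge absolutely. Letting $B\to\infty$ and then $Q\to\infty$ in the second bound, we obtain
\begin{equation}\label{circle}
\lim_{B\to\infty}B^{1-\iota}\sum_{s\in\cC_n,\ \ell(s)=0}\gamma(s)=2c_Y\zeta(\iota)\sum_{q\ge1}A(q)\int_\R I(\beta)\,d\beta .
\end{equation}

To evaluate the series, put $b_j=\sum_{i\le j}A(p^i)$. Recall that $\sum_{i\le j}c_{p^i}(x)$ is $p^j$ if $p^j\mid x$, and is $0$ otherwise. Separating the terms with $p\nmid d$ from those with $p\mid d$, we find for $j\ge1$ that
$$b_j=(1-p^{-\iota})\,p^j\nu_p\{\|\ell\|_p\le p^{-j}\}+p^{1-\iota}b_{j-1}.$$
Hence $\sigma_p$ exists, and $\lim_jb_j=\sigma_p(1-p^{-\iota})/(1-p^{1-\iota})$. Consequently
$$\zeta(\iota)\sum_qA(q)=\zeta(\iota-1)\prod_p\sigma_p,$$
and the product converges absolutely.

The function $I$ is the integrable Fourier transform of a finite measure on $\R$. By Fourier inversion,
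$$\int_\R I(\beta)\,d\beta=\lim_{\eta\to0}\frac1{2\eta}\int_0^\infty\exp(-\pi t^2)\,G(\eta/t)\,d(t^\iota),$$
and this is positive by Observation \ref{pos}. Substitute $t=\eta\sqrt x$. Karamata's theorem shows that $\int_0^xG(v^{-1/2})v^{\iota/2-1}\,dv$ is asymptotic to a constant multiple of $x^{(\iota-1)/2}$. As $G$ is monotone, taking differences over intervals $[x,(1+\eps)x]$ shows that $G(\eta)/\eta$ converges. So $\sigma_\infty$ exists, and dominated convergence gives
$$\int_\R I(\beta)\,d\beta=\frac\iota{\iota-1}\,\sigma_\infty\int_0^\infty\exp(-\pi t^2)\,d(t^{\iota-1}).$$

The right side of \eqref{circle} is thus $2\zeta(\iota-1)c_X\int_0^\infty\exp(-\pi t^2)\,d(t^{\iota-1})$, and $c_X>0$ by Observation \ref{pos}. A second application of Karamata's theorem gives
$$\#\{s\in\cC_n:|s|\le B,\ \ell(s)=0\}\sim2\zeta(\iota-1)c_XB^{\iota-1}.$$
Each rational point of $X$ corresponds to two primitive spinors. M\"obius inversion therefore yields $N_X(B)\sim c_XB^{\iota-1}$.
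\end{proof}

\begin{thebibliography}{99}
\bibitem{BGT} N. H. Bingham, C. M. Goldie and J. L. Teugels, \emph{Regular variation}, Cambridge University Press, 1987.
\bibitem{Birch} B. J. Birch, \emph{Forms in many variables}, Proc. Roy. Soc. Ser. A \textbf{265} (1962), 245--263.
\bibitem{BB} V. Blomer and J. Br\"udern, \emph{Counting in hyperbolic spikes: the diophantine analysis of multihomogeneous diagonal equations}, arXiv:1402.1122.
\bibitem{Chev} C. Chevalley, \emph{The algebraic theory of spinors}, Columbia University Press, 1954.
\bibitem{EM} M. G. Eastwood and P. W. Michor, \emph{Some remarks on the Pl\"ucker relations}, arXiv:math/9905090.
\bibitem{FMT} J. Franke, Yu. I. Manin and Yu. Tschinkel, \emph{Rational points of bounded height on Fano varieties}, Invent. Math. \textbf{95} (1989), 421--435.
\bibitem{Katz} Y. R. Katznelson, \emph{Integral matrices of fixed rank}, Proc. Amer. Math. Soc. \textbf{120} (1994), 667--675.
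\bibitem{Lovett} S. Lovett, \emph{The analytic rank of tensors and its applications}, Discrete Anal. (2019), Paper No. 7.
\bibitem{Mignot} T. Mignot, \emph{Points de hauteur born\'ee sur les hypersurfaces lisses de l'espace triprojectif}, arXiv:1403.6975.
\bibitem{Peyre} E. Peyre, \emph{Hauteurs et mesures de Tamagawa sur les vari\'et\'es de Fano}, Duke Math. J. \textbf{79} (1995), 101--218.
\bibitem{Schindler} D. Schindler, \emph{Manin's conjecture for certain biprojective hypersurfaces}, J. reine angew. Math. \textbf{714} (2016), 209--250.
\bibitem{Schmidt} W. M. Schmidt, \emph{Asymptotic formulae for point lattices of bounded determinant and subspaces of bounded height}, Duke Math. J. \textbf{35} (1968), 327--339.
\bibitem{Siegel} C. L. Siegel, \emph{A mean value theorem in geometry of numbers}, Ann. of Math. \textbf{46} (1945), 340--347.
\bibitem{Thunder} J. L. Thunder, \emph{Points of bounded height on Schubert varieties}, Int. J. Number Theory \textbf{4} (2008).
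\bibitem{Equiv} \emph{Manin's conjecture for equivariant compactifications of algebraic groups and homogeneous spaces}, preprint, arXiv:2612.37749.
\end{thebibliography}

\end{document}
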